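\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{coro}[teo]{Corollary}
\newtheorem{propo}[teo]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\eps}{\epsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\CC}{\mathcal{C}}

\title[Complexity of intersections of real hypersurfaces]{Complexity of intersections of real hypersurfaces and polar degrees of semialgebraic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\R^n=V_0\supseteq V_1\supseteq\dots\supseteq V_\ell$ be real algebraic sets, where $V_j$ is cut out of $V_{j-1}$ by equations of degree at most $d_j$ and $d_1\le\dots\le d_\ell$. Assume that the \emph{real} dimension of $V_j$ is at most $p_j$, with $n\ge p_1\ge\dots\ge p_\ell\ge0$. We prove that the total Betti number of $V_\ell$ satisfies
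$$b(V_\ell)\le 8^n\,d_1^{\,n-p_1}d_2^{\,p_1-p_2}\cdots d_{\ell-1}^{\,p_{\ell-2}-p_{\ell-1}}d_\ell^{\,p_{\ell-1}}.$$
No smoothness or transversality is assumed, and the bound is sharp except for the value $8$. This solves a problem of Barone and Basu: an estimate of this shape was known for the number of connected components, and for the total Betti number only when $\ell\le2$. For the proof we attach to every closed semialgebraic set a sequence of polar degrees. These bound its Betti numbers, vanish below its real codimension, and satisfy a B\'ezout inequality for arbitrary intersections. We give applications to sign conditions and to intersections of real quadrics.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the topology of a real algebraic set that is cut out in several steps:
$$V_j=\{x\in\R^n\,|\,Q(x)=0\text{ for all }Q\in\Q_1\cup\dots\cup\Q_j\},\qquad j=1,\dots,\ell.$$
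Here $\Q_j$ is a finite family of real polynomials of degree at most $d_j$, and $1\le d_1\le\dots\le d_\ell$. We want to estimate $b(V_\ell)$, the sum of the Betti numbers of $V_\ell$.

The classical estimate of Oleinik, Petrovskii, Thom and Milnor is $O(d_\ell)^n$. Much better ones hold for special systems, such as Barvinok's polynomial bound for few quadrics \cite{Ba} and its sharp form due to Lerario \cite{Le}. All of these depend only on the shape of the equations, and they miss a basic feature of real geometry: a single equation can lower the dimension by any amount. Even four quadrics can cut out a curve of arbitrarily high degree (Example \ref{ex:curve}). If $V_1$ is a curve, the next equation should cost a factor $d_2$, and not $d_2^{n-1}$.

Let us therefore fix integers $n=p_0\ge p_1\ge\dots\ge p_\ell\ge0$ with $\dim_\R V_j\le p_j$, and consider the \emph{real B\'ezout number}
$$B=d_1^{\,p_0-p_1}\cdots d_{\ell-1}^{\,p_{\ell-2}-p_{\ell-1}}\,d_\ell^{\,p_{\ell-1}}.$$
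Motivated by incidence geometry, Barone and Basu \cite{BB2} proved that $V_\ell$ has at most $O(n)^{2n}B$ connected components, provided the degrees grow fast enough. They posed the problem of extending this to all Betti numbers. Basu and Rizzie \cite{BR} settled the case $\ell=2$ and described the general case as ``a challenging open problem in real algebraic geometry''. We solve it (Theorem \ref{numerical}):
\begin{equation}\label{intronum}
b(V_\ell)\le 8^n B.
\end{equation}
The coefficient field is arbitrary and no growth condition is needed. The constant is new also for connected components. The value $B$ is attained, and an exponential factor cannot be avoided. Theorem \ref{semi} is the corresponding statement for closed semialgebraic subsets of $V_\ell$ and for sign conditions.

Inequality (\ref{intronum}) comes from an intrinsic one. To every closed semialgebraic set $S\subset\R^n$ we attach a \emph{polar polynomial}
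$$\Delta_S(t)=\delta_0(S)+\delta_1(S)t+\dots+\delta_n(S)t^n,\qquad\delta_i(S)\in\N.$$
It depends on the set and not on a formula defining it, and $\Delta_{\R^n}=1$. It controls the topology and detects the real dimension:
\begin{equation}\label{introbasic}
b(S)\le\Delta_S(1),\qquad\qquad\delta_i(S)=0\quad\text{for }i<n-\dim_\R S.
\end{equation}
Our main technical result (Theorem \ref{main}) says, in its simplest case, that for \emph{every} $S$ and \emph{every} polynomial $P$ of degree at most $d$
\begin{equation}\label{introcut}
\Delta_{S\cap\{P\le0\}}(t)\preceq\Delta_S(t)\cdot\frac{1+t}{1-(d-1)t},
\end{equation}
where $\preceq$ compares power series coefficient by coefficient. To get (\ref{intronum}) we apply (\ref{introcut}) $\ell$ times, and after each step we discard the coefficients that vanish by (\ref{introbasic}).

The same inequality gives a B\'ezout theorem for any two closed semialgebraic sets with compact intersection (Corollary \ref{two}):
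$$b(S\cap T)\le2\,\Delta_S(1)\,\Delta_T(1).$$
It also combines the real dimension with the polynomial bounds for quadrics. If $X\subset\R^n$ is an intersection of $k$ quadrics, of real dimension $p$, and $Y$ is defined by equations of degree at most $d$, then
$$b(X\cap Y)\le 4^{k+1}\binom{n+k-1}{k-1}(2d)^{p}.$$

The polar polynomial is the class of a complex cycle, modelled on Kashiwara's characteristic cycle \cite{KS}. The latter records Euler characteristics of local Morse groups, so it cannot bound Betti numbers of real sets. We record total dimensions instead, and we take their maximum over the real chambers of each complex conormal variety. The resulting cycle is no longer additive. The point of the proof is that it is still semicontinuous when a family of sets shrinks to its limit.

Section 2 recalls the known bounds and related ideas. Section 3 collects the facts we need from stratified Morse theory. Section 4 defines the polar polynomial and proves (\ref{introbasic}). Section 5 treats transversal intersections, and Section 6 removes the transversality assumption and proves (\ref{introcut}). Section 7 derives (\ref{intronum}) and discusses its sharpness. Section 8 contains the applications to quadrics.

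Throughout, cohomology has coefficients in a fixed field $\F$, and $b(X,Y)$ is the total dimension of $H^*(X,Y)$. Dimensions of semialgebraic sets are real; varieties are complex. We use Hardt's triviality theorem and the dimension theory of semialgebraic sets \cite{BCR} freely.

\section{Complexity of intersections of real hypersurfaces}

We review here what the literature gives for the sets $V_j$. If $V\subset\R^n$ is defined by any number of equations of degree at most $d$, then \cite{Mi}:
$$\textrm{Milnor's bound:}\quad b(V)\le d(2d-1)^{n-1}.$$
For sets defined by $k$ quadratic inequalities Barvinok \cite{Ba} replaced this by $n^{O(k)}$. For an intersection $X$ of $k$ quadrics in $\RP^n$, with $\F=\mathbb Z_2$, the right exponent was found in \cite{Le}:
$$\textrm{Lerario's bound:}\quad b(X)\le O(n)^{k-1}.$$
The real dimension enters in \cite{BB1} for two degrees and in \cite{BB2} in general. If $\ell\le n$, $2\le d_1\le d_2$, and $d_{j+1}\ge(n+1)d_j$ for $j\ge2$, then:
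$$\textrm{Barone--Basu's bound:}\quad b_0(V_\ell)\le O(n)^{2n}B.$$
Walsh \cite{Wa} proved related estimates for connected components in terms of the degree of a variety. The proof in \cite{BB2} replaces each $V_j$ by approximating varieties of the expected dimension. This is enough to count components, but it does not control higher homology. The case $\ell=2$ of the total Betti number was obtained in \cite{BR} using stratified Morse theory and Lefschetz duality.

Bounds for complex varieties, such as those of \cite{WZ}, can be transferred to real points by Smith's inequality, but they do not give (\ref{intronum}). For instance, let $Q_1=x_2^2+\dots+x_n^2$ and let $Q_2$ be generic of degree $d$. Then $V_2$ has at most $d$ points, whereas the complex zero set has total Betti number of order $d^{n-1}$.

Several ingredients of our method are known in other settings. Polar multiplicities bound the cohomology of complex constructible sheaves in the work of Massey \cite{Ma}. Degrees of characteristic cycles underlie Sawin's quantitative sheaf theory \cite{Sa}. Limits of conormal varieties are studied in \cite{Kl}, and limits of real characteristic cycles in \cite{SV}. For a complex variety, the numbers $\delta_i$ below are the bidegrees of \cite{MRWW}; the relation between polar degrees and the distance function is in \cite{DHOST}.

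\section{The Morse theory approach}

Let $S\subset\R^n$ be closed and semialgebraic. By a \emph{stratification} $\A$ of $S$ we mean a finite Whitney stratification by connected Nash submanifolds. For a stratum $A$ we set
$$N(A)=\{(x,\xi)\in A\times\R^n\,|\,\xi\perp T_xA\}.$$
This is a connected Nash manifold of dimension $n$, and the union $N(\A)$ of all the $N(A)$ is closed. A point of $N(A)$ is \emph{nondegenerate} if it is not in the closure of $N(A')$ for any other stratum $A'$.

Let $f$ be a polynomial. A point $x\in A$ is \emph{critical} if $(x,\nabla f(x))\in N(A)$. We say that $f$ is \emph{Morse at} $x$ if moreover this pair is nondegenerate and so is the Hessian of $f|_A$ at $x$. For a sufficiently small open ball $U$ centered at $x$, put
$$\mu(S,f,x)=b\big(S\cap U,\;S\cap U\cap\{f<f(x)\}\big).$$
This number depends only on the germ of $S$ at $x$. It is the total dimension of the cohomology of the stalk $(R\Gamma_{\{f\ge f(x)\}}\F_S)_x$.

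The following facts are standard; see \cite[Part I, Chapters 3 and 7]{GM}, \cite[Section 5.4]{KS} and \cite[Chapters 1 and 5]{Sch}.

\begin{propo}\label{morse}
Let $\A$ be a stratification of $S$.
\begin{itemize}
\item[i)] The microsupport of $\F_S$ is contained in $N(\A)$. In particular $\mu(S,f,x)=0$ if $x$ is not critical.
\item[ii)] Let $(x,\xi)\in N(A)$ be nondegenerate, let $\nabla f(x)=\xi$, and let $M$ be a Nash submanifold through $x$ with $T_xM\oplus T_xA=\R^n$. Then $\mu(S\cap M,f,x)$ does not depend on the choice of $M$ and $f$. It equals $\mu(S,f,x)$ if $f$ is Morse at $x$.
\item[iii)] Assume that the sublevel sets of $f|_S$ are compact, that there are finitely many critical points, and that $c'<c''$ are not critical values. Then
$$b\big(S\cap\{f\le c''\},\,S\cap\{f\le c'\}\big)\le\sum_{c'<f(x)<c''}\mu(S,f,x),$$
with equality if there is only one critical value in $(c',c'')$.
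\item[iv)] (Thom--Sebastiani) For a sum of functions of separate variables,
$$\mu\big(S_1\times S_2,f_1+f_2,(x_1,x_2)\big)=\mu(S_1,f_1,x_1)\,\mu(S_2,f_2,x_2).$$
\end{itemize}
\end{propo}

Our test functions are the squared distances $\rho_u(y)=\frac12\|y-u\|^2$. We define
$$\pi(x,\xi)=x-\xi,\qquad\mu_S(x,\xi)=\mu(S,\rho_{x-\xi},x).$$
Since $\nabla\rho_{x-\xi}(x)=\xi$, the critical points of $\rho_u$ correspond to the points of $N(\A)\cap\pi^{-1}(u)$; for generic $u$ there are finitely many. The function $\mu_S$ does not depend on $\A$ and vanishes outside $N(\A)$. By Hardt's theorem it takes finitely many values and its level sets are semialgebraic.

We call a semialgebraic subset of $\R^n\times\R^n$ \emph{negligible} if its dimension is less than $n$. A negligible set misses $\pi^{-1}(u)$ for almost every $u$.

\begin{example}
The simplest case shows what has to be done. Suppose that $V_1$ is a compact $p$-manifold, consisting of smooth points of a $p$-dimensional variety $W$, and that a hypersurface of degree $d$ meets it transversally. The critical points of a generic linear function on the intersection can be counted over $\C$. The count is a polynomial of degree $p$ in $d$, whose coefficients are given by the polar degrees of $W$. This is the growth in $d$ that we want. In general we have to allow singularities, to allow tangencies, and to bound the polar degrees of $W$ without knowing equations for $W$. Theorem \ref{main} does the three things at once.
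\end{example}

\section{Conormal varieties}

For an irreducible variety $W\subset\C^n$, let $C(W)\subset\C^n\times\C^n$ be the closure of the set of pairs $(x,\xi)$ with $x$ a smooth point of $W$ and $\xi\cdot v=0$ for all $v\in T_xW$. The product is the bilinear one. The variety $C(W)$ is irreducible of dimension $n$, and it is invariant under scaling of $\xi$. If $a,b$ are the two hyperplane classes, we write the class of its closure in $\CP^n\times\CP^n$ as
$$[\overline{C(W)}]=\sum_{i=0}^n\delta_i(W)\,a^ib^{n-i},\qquad\text{and we set}\quad\Delta_W(t)=\sum_{i=0}^n\delta_i(W)t^i.$$
In the same way every effective $n$-cycle $Z$ on $\CP^n\times\CP^n$ has a polynomial $\Delta_Z$, whose coefficients are nonnegative.

By Bertini's theorem, $\delta_i(W)$ is the number of points of $C(W)\cap(L\times L')$, where $L$ and $L'$ are generic affine subspaces of dimensions $i$ and $n-i$. These points avoid any given proper subvariety of $C(W)$. In particular $\delta_i(W)=0$ for $i<\operatorname{codim}W$, and $\delta_i(W)=\deg W$ for $i=\operatorname{codim}W$.

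We will use the \emph{refined B\'ezout theorem} \cite[Section 12.2]{Fu}. On a product of projective spaces, the isolated intersection points of two effective cycles of complementary dimensions, weighted by the coefficients of the cycles, number at most the intersection product.

Let $P_1,\dots,P_s$ be polynomials with $\deg P_i\le e_i$, where $e_i\ge1$. For $I\subset\{1,\dots,s\}$, let $W^I$ be the set of smooth points $x\in W$ at which the differentials of the $P_i$, $i\in I$, are independent on $T_xW$. For $c\in\C^s$ and $e\ge1$ put
$$W^I(c)=W^I\cap\{P_i=c_i,\ i\in I\},\qquad h_e(t)=\sum_{r\ge1}e(e-1)^{r-1}t^r .$$
Notice that $1+h_e=(1+t)/(1-(e-1)t)$.

\begin{lemma}\label{section}
If $W'$ runs over the irreducible components of the closure of $W^I(c)$, then
$$\sum_{W'}\Delta_{W'}\preceq\Delta_W\prod_{i\in I}h_{e_i}.$$
\end{lemma}

\begin{proof}
By induction it is enough to treat one nonconstant polynomial $P$, of degree at most $e$, and $c=0$. All the $\delta_0(W')$ vanish, so let $1\le i\le n$. Take generic $L$ and $L'=\{\eta\,|\,R\eta=v\}$, where $R:\C^n\to\C^i$ is linear and surjective and $v\ne0$. Every point of $C(W')\cap(L\times L')$ has $x\in W^I(0)$ and can be written in a unique way as
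$$(x,\eta)=\big(x,\lambda(\xi+\nabla P(x))\big),\qquad(x,\xi)\in C(W),\quad\lambda\ne0.$$
Let $R':\C^n\to\C^i/\C v$ be induced by $R$, and consider the variety
$$Y=\{(x,\xi)\,|\,x\in L,\ P(x)=0,\ R'(\xi+\nabla P(x))=0\},$$
which has pure dimension $(i-1)+(n-i+1)=n$. The point $(x,\xi)$ lies in $C(W)\cap Y$, and it determines $\lambda$ through $\lambda R(\xi+\nabla P(x))=v$. The same formula sends the nearby points of $C(W)\cap Y$ injectively into the finite set $C(W')\cap(L\times L')$. Hence $C(W)\cap Y$ has at least $\sum_{W'}\delta_i(W')$ isolated points, and
$$\sum_{W'}\delta_i(W')\le\sum_{l=0}^n\delta_l(W)\,\big(a^lb^{n-l}\cdot[\overline Y]\big).$$

The number $a^lb^{n-l}\cdot[\overline Y]$ counts the points of $Y\cap(K\times K')$, for generic affine subspaces $K$ of codimension $l$ and $K'$ of dimension $l$. It is zero if $l\ge i$. If $l<i$, then $R'$ is injective on $K'$, so $\xi$ is determined by $x$. The point $x$ lies in $L\cap K$, which has dimension $i-l$. It is subject to $P(x)=0$ and to $-R'\nabla P(x)\in R'K'$, and the latter condition amounts to $i-1-l$ equations of degree at most $e-1$. Thus there are at most $e(e-1)^{i-1-l}$ such points, as required.
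\end{proof}

\begin{lemma}\label{product}
For irreducible $W_1\subset\C^{n_1}$ and $W_2\subset\C^{n_2}$ we have $\Delta_{W_1\times W_2}\preceq\Delta_{W_1}\Delta_{W_2}$.
\end{lemma}

\begin{proof}
Let $n=n_1+n_2$. Since $C(W_1\times W_2)=C(W_1)\times C(W_2)$, the number $\delta_i(W_1\times W_2)$ counts the solutions $z_\nu\in C(W_\nu)$ of $\phi_1(z_1)=\phi_2(z_2)$, where $\phi_\nu:\C^{n_\nu}\times\C^{n_\nu}\to\C^{n-i}\times\C^i$ is a product of two generic affine maps. There are no solutions unless each $\phi_\nu$ is generically finite on $C(W_\nu)$.

In that case let $\Gamma_\nu$ be the closure of $\phi_\nu(C(W_\nu))$ in $\CP^{n-i}\times\CP^i$, with coefficient the degree of the map. The constant terms of the $\phi_\nu$ are generic, so the solutions lie over isolated intersection points that are general on both cycles. Their number is therefore at most
$$\Gamma_1\cdot\Gamma_2=\sum_j(\Gamma_1\cdot a^{n_1-j}b^j)\,(\Gamma_2\cdot a^{n_2-i+j}b^{i-j}).$$
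Finally $\Gamma_\nu\cdot a^{n_\nu-j}b^j$ counts finitely many points of $C(W_\nu)$, cut out by $n_\nu-j$ affine equations in $x$ and $j$ in $\xi$. So it is at most $\delta_j(W_\nu)$.
\end{proof}

We now return to a closed semialgebraic set $S\subset\R^n$. For an irreducible $W\subset\C^n$, let $m_W(S)$ be the largest integer $m\ge1$ such that
$$\{(x,\xi)\in C(W)\cap\R^{2n}\,|\,\mu_S(x,\xi)\ge m\}\quad\text{is Zariski dense in }C(W),$$
and let $m_W(S)=0$ if there is no such integer. The \emph{polar polynomial} of $S$ is
$$\Delta_S(t)=\sum_{i=0}^n\delta_i(S)t^i=\sum_Wm_W(S)\,\Delta_W(t).$$
For example $\Delta_{\R^n}=1$, and a union of $r\ge1$ lines through the origin of $\R^2$ has $\Delta_S=rt+(r-1)t^2$. The sum is finite by the next lemma. For a stratum $A$ we denote by $W_A$ its Zariski closure in $\C^n$, which is irreducible and has the same dimension as $A$.

\begin{lemma}\label{exceptional}
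Let $\A$ be a stratification of $S$. If $m_W(S)>0$, then $W=W_A$ for some stratum $A$, and $\pi:C(W)\to\C^n$ is dominant. Moreover there is a negligible set $E$ such that for every stratum $A$ and every $(x,\xi)\in N(A)\setminus E$:
$$x\text{ is a smooth point of }W_A,\qquad\rho_{x-\xi}\text{ is Morse at }x,\qquad\mu_S(x,\xi)\le m_{W_A}(S).$$
\end{lemma}

\begin{proof}
The singular points of $W_A$ form a subset of $A$ of smaller dimension. So $N(A)\subset C(W_A)$, and the first condition fails only on a negligible set. Since $\mu_S$ vanishes outside $N(\A)$, the inequality $m_W(S)>0$ forces $C(W)=C(W_A)$ for some $A$, hence $W=W_A$. The map $\pi|_{N(A)}$ is a local diffeomorphism along $\xi=0$, which gives dominance.

Degenerate pairs lie in the frontiers of the $N(A')$, which are negligible. The determinant of the Hessian of $\rho_{x-\xi}|_A$ at $x$ is a Nash function on $N(A)$, equal to $1$ for $\xi=0$, so its zero set is negligible. Finally the subset of $N(A)$ where $\mu_S>m_{W_A}(S)$ is not Zariski dense in $C(W_A)$, so it is negligible too.
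\end{proof}

\begin{propo}\label{basic}
Let $S\subset\R^n$ be closed and semialgebraic, of dimension $p$.
\begin{itemize}
\item[i)] $\delta_i(S)=0$ for $i<n-p$, and $\delta_{n-p}(S)$ is the degree of the $p$-dimensional part of the Zariski closure of $S$.
\item[ii)] $b(S)\le\Delta_S(1)$. If $S$ is compact, then $b(S)\le\delta_n(S)$.
\item[iii)] $\Delta_{S\times T}\preceq\Delta_S\Delta_T$ for every closed semialgebraic $T\subset\R^{n'}$.
\end{itemize}
\end{propo}

\begin{proof}
i) All the $W_A$ have dimension at most $p$. A stratum of dimension $p$ is open in $S$, so $m_{W_A}(S)=1$ by Proposition \ref{morse} ii).

ii) For generic $u\in\R^n$ the space $\pi^{-1}(u)$ misses $E$ and meets each $C(W_A)$ in a finite set. Its closure in $\CP^n\times\CP^n$ is the graph of a projective automorphism, of class $\sum a^ib^{n-i}$. So this finite set has at most $\Delta_{W_A}(1)$ points. Since $S$ retracts by deformation onto its intersection with a large ball, Proposition \ref{morse} iii) applied to $\rho_u$ gives $b(S)\le\sum_Wm_W(S)\Delta_W(1)$.

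If $S$ is compact we use $f(x)=\xi\cdot x$ with $\xi$ generic. At each critical point $x$ we have $(x,\xi)\notin E$, and $f$ is Morse at $x$ by Sard's theorem. Hence $\mu(S,f,x)=\mu_S(x,\xi)$ by Proposition \ref{morse} ii). The number of points of $C(W)$ with second coordinate $\xi$ is $\delta_n(W)$, and we conclude as before.

iii) Use a product stratification. Proposition \ref{morse} iv) and Lemma \ref{exceptional} give $m_{W_1\times W_2}(S\times T)\le m_{W_1}(S)\,m_{W_2}(T)$, and no other variety contributes. Now apply Lemma \ref{product}.
\end{proof}

\section{Transversality arguments}

In this section we cut $S$ by inequalities in general position. A \emph{monotone formula} $\Phi(F)$ is built from the inequalities $F_1\le0,\dots,F_s\le0$ using ``and'' and ``or''; we allow the constants true and false. We write $\{\Phi(F)\}$ for the closed set that it defines. The first lemma says that the Morse groups at a corner are controlled by those of the edge.

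\begin{lemma}\label{corner}
Let $x$ be a point of a stratum $A$ of $S$. Let $F_1,\dots,F_r$ vanish at $x$ and have independent differentials on $T_xA$. Put $H_J=\{F_i=0,\ i\in J\}$ and $H=H_{\{1,\dots,r\}}$. Assume that $x$ is not a critical point of $f|_{A\cap H_J}$ for any proper subset $J$ of $\{1,\dots,r\}$. Then for every monotone formula
$$\mu(S\cap\{\Phi(F)\},f,x)\le2^r\mu(S\cap H,f,x).$$
The factor $2^r$ can be omitted if $\Phi$ is the conjunction of all the inequalities.
\end{lemma}

\begin{proof}
We work near $x$, write $\mu(\cdot)$ for $\mu(\cdot,f,x)$, and use induction on $r$. The case $r=0$ is trivial.

Let $S_0\subset S_1$ be the subsets of $S$ obtained by replacing $F_r\le0$ in $\Phi$ with false and with true. By transversality, the signs of $F_1,\dots,F_{r-1}$ refine the strata of $S$ to a Whitney stratification, and $S_0,S_1$ are closed unions of its strata. Let $\Lambda$ be the orthogonal complement of $T_x(A\cap H_{\{1,\dots,r-1\}})$. By assumption neither $\nabla f(x)$ nor $\nabla F_r(x)$ belongs to $\Lambda$. In particular $\mu(S_0)=0$.

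Let $T$ be $S_0$ or $S_1$. The fiber at $x$ of the microsupport of $\F_T$ is contained in $\Lambda$. For the constant sheaves on $\{F_r\le0\}$ and on $\{F_r<0\}$ the fibers are the opposite rays $\R_{\le0}\nabla F_r(x)$ and $\R_{\ge0}\nabla F_r(x)$ \cite[Proposition 5.3.3]{KS}. These rays meet $\Lambda$ only at zero. In this situation the microsupport of a tensor product is contained in the sum of the microsupports \cite[Proposition 5.4.14]{KS}. So for $\F_{T\cap\{F_r\le0\}}$ and $\F_{T\cap\{F_r<0\}}$ the fibers are contained respectively in
$$\Lambda+\R_{\le0}\nabla F_r(x)\qquad\text{and}\qquad\Lambda+\R_{\ge0}\nabla F_r(x).$$
These two sets intersect in $\Lambda$, so $\nabla f(x)$ misses one of them. If it misses the first, then $\mu(T\cap\{F_r\le0\})=0$. If it misses the second, the exact sequence
$$0\to\F_{T\cap\{F_r<0\}}\to\F_{T\cap\{F_r\le0\}}\to\F_{T\cap\{F_r=0\}}\to0$$
gives $\mu(T\cap\{F_r\le0\})=\mu(T\cap\{F_r=0\})$.

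Now $S\cap\{\Phi(F)\}$ is the union of $S_1\cap\{F_r\le0\}$ and $S_0$, which meet in $S_0\cap\{F_r\le0\}$. The Mayer--Vietoris sequence yields
$$\mu(S\cap\{\Phi(F)\})\le\mu(S_1\cap\{F_r=0\})+\mu(S_0\cap\{F_r=0\}).$$
The inductive hypothesis for $S\cap\{F_r=0\}$ applies to both terms. For a conjunction $S_0$ is empty.
\end{proof}

Let now $P_1,\dots,P_s$ be arbitrary real polynomials and let $\Phi$ be a monotone formula. To reach general position it is enough to move the constant terms. For $g\in\R^s$ and $\eps>0$ put
$$S_\eps=S\cap\{\Phi(P-\eps g)\}.$$

\begin{propo}\label{perturb}
There is a vector $g$ with positive entries such that the following holds for every small enough $\eps>0$. Outside a negligible set, every pair $(x,\eta)$ with $\mu_{S_\eps}(x,\eta)>0$ lies in the conormal bundle of $W^I(\eps g)$ for some $W$ and $I$ such that
$$\mu_{S_\eps}(x,\eta)\le2^{|I|}m_W(S).$$
For a conjunction the factor $2^{|I|}$ can be omitted.
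\end{propo}

\begin{proof}
Fix $\A$ and $E$ as in Lemma \ref{exceptional}. Call $c\in\R^s$ \emph{good} if, for every $I$:
\begin{itemize}
\item $(c_i)_{i\in I}$ is a regular value of $(P_i)_{i\in I}$ on every stratum;
\item $E\cap\{P_i(x)=c_i,\ i\in I\}$ is empty or has dimension less than $n-|I|$.
\end{itemize}
By the semialgebraic Sard theorem, and because $\dim E<n$, all $c$ outside a proper algebraic subset are good. Choose $g$ with positive entries outside this subset. Then $\eps g$ is good for all but finitely many $\eps$.

Fix such an $\eps$, and put $F_i=P_i-\eps g_i$ and $H_I=\{F_i=0,\ i\in I\}$. The set $S_\eps$ is stratified by connected components of the sign conditions of $F$ on the strata of $S$. So let $\mu_{S_\eps}(x,\eta)>0$, let $x\in A$, and let $I$ be the set of indices with $F_i(x)=0$. We can write uniquely
$$\eta=\xi+\sum_{i\in I}\lambda_i\nabla P_i(x),\qquad(x,\xi)\in N(A).$$
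After discarding a negligible set of pairs $(x,\eta)$ we may assume three things. First, all the $\lambda_i$ are nonzero. Second, $(x,\xi)\notin E$; here we use the second condition on $\eps g$. Third, $f=\rho_{x-\eta}$ is Morse at $x$ on $S\cap H_I$; here we use Lemma \ref{exceptional} for this set, with the stratification induced by $\A$.

By the first assumption, Lemma \ref{corner} gives
$$\mu_{S_\eps}(x,\eta)\le2^{|I|}\mu(S\cap H_I,f,x).$$
Let $L$ be an affine subspace through $x$ complementary to $T_x(A\cap H_I)$. Near $x$, the set $M=L\cap H_I$ is a Nash manifold with $T_xM\oplus T_xA=\R^n$. The polynomial $\tilde f=f-\sum\lambda_iF_i$ agrees with $f$ on $M$, and $\nabla\tilde f(x)=\xi$. Using Proposition \ref{morse} ii) first for $S\cap H_I$ and then for $S$, we get
$$\mu(S\cap H_I,f,x)=\mu(S\cap M,\tilde f,x)=\mu_S(x,\xi)\le m_{W_A}(S).$$
Finally, $x$ is a smooth point of $W_A$ with tangent space $T_xA\otimes\C$. Hence $(x,\eta)$ lies in the conormal bundle of $W_A^I(\eps g)$.
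\end{proof}

\section{A topological bound}

We now let $\eps$ tend to zero. Let us call $I\subset\{1,\dots,s\}$ \emph{independent} if the gradients of the $P_i$, $i\in I$, are linearly independent at some point of $\C^n$. The empty set is independent.

\begin{teo}\label{main}
Let $S\subset\R^n$ be closed and semialgebraic. Let $P_1,\dots,P_s$ be real polynomials with $\deg P_i\le e_i$, where $e_i\ge1$, and let $\Phi$ be a monotone formula. Then $S'=S\cap\{\Phi(P)\}$ satisfies
$$\textrm{\emph{Topological bound:}}\qquad\Delta_{S'}\preceq\Delta_S\sum_{I\ \mathrm{independent}}2^{|I|}\prod_{i\in I}h_{e_i}.$$
If $\Phi$ is the conjunction of all the inequalities, the factors $2^{|I|}$ can be omitted.
\end{teo}

\begin{proof}
Let $g$ and $S_\eps$ be as in Proposition \ref{perturb}. We write the proof with the factors $2^{|I|}$; for a conjunction one erases them throughout.

\smallskip
\emph{The limit cycle.} For each $W$ with $m_W(S)>0$ and each $I$, consider
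$$\CC^\circ_{W,I}=\{(x,\eta,\eps)\in\C^{2n+1}\,|\,(x,\eta)\text{ is in the conormal bundle of }W^I(\eps g)\}.$$
This set is empty unless $I$ is independent. Since $(P_i)_{i\in I}$ is a submersion on $W^I$, it is smooth of pure dimension $n+1$, and $\eps$ is a submersion on it. Its reduced closure $\CC_{W,I}$ in $\CP^n\times\CP^n\times\C$ is therefore flat over $\C$. The cycle of a general fiber is the closure of the conormal bundle of $W^I(\eps g)$, with multiplicity one. Let $Z_{W,I}$ be the cycle of the fiber over $\eps=0$. It is effective and has the same class as the general fiber, so Lemma \ref{section} gives
$$\Delta_{Z_{W,I}}\preceq\Delta_W\prod_{i\in I}h_{e_i}.$$

Fix a variety $W'$ with $m=m_{W'}(S')>0$, and let $a_{W,I}$ be the coefficient of $\overline{C(W')}$ in $Z_{W,I}$. We will prove that
\begin{equation}\label{claim}
m\le\sum_{W,I}2^{|I|}m_W(S)\,a_{W,I}.
\end{equation}
This implies the theorem. Indeed it shows that the cycle
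$$\sum_{W,I}2^{|I|}m_W(S)Z_{W,I}-\sum_{W'}m_{W'}(S')\overline{C(W')}$$
is effective, and the polynomial of an effective cycle has nonnegative coefficients.

\smallskip
\emph{The limit is Lagrangian.} Fix a stratification of $S'$. Let $Y\subset\C^{2n}$ be the union of the varieties $C(W_{A'})$, for $A'$ a stratum of $S'$, and of the affine parts of the supports of all the $Z_{W,I}$. It has pure dimension $n$, and $C(W')$ is one of its components.

The form $\alpha=\eta\cdot dx$ vanishes on the smooth part of $Y$. This is clear for conormal varieties, and for their limits we recall the classical argument (cf.\ \cite{Kl}). We have $\alpha\wedge d\eps=0$ on $\CC^\circ_{W,I}$. At a general point of a component of $\{\eps=0\}$, the normalization of $\CC_{W,I}$ is smooth and $\eps$ is a power of a local coordinate $\sigma$. Then $\alpha\wedge d\sigma=0$, so $\alpha$ vanishes on $\{\sigma=0\}$, hence on its image.

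\smallskip
\emph{Choice of a distance function.} Put $Y_u=Y\cap\pi^{-1}(u)$. We claim that the following hold for $u$ outside a proper algebraic subset of $\C^n$.
\begin{itemize}
\item[(a)] $Y_u$ is finite. At each of its points $Y$ is smooth and $\pi|_Y$ is a local biholomorphism.
\item[(b)] For $z\in Y_u\cap C(W')$, the fiber of $(\pi,\eps):\CC_{W,I}\cap\C^{2n+1}\to\C^{n+1}$ over $(u,0)$ has length at most $a_{W,I}$ at $(z,0)$.
\item[(c)] The function $\frac12\eta\cdot\eta$ is injective on $Y_u$.
\end{itemize}
Property (a) is generic smoothness. For (b), notice that on a dense open subset of $C(W')$ the structure sheaf of the fiber $\{\eps=0\}$ has a filtration with $a_{W,I}$ quotients, each isomorphic to $\mathcal O_{C(W')}$. By (a), each quotient contributes at most one to the length.

For (c), write the points of $Y_u$ locally as holomorphic functions $(x_j(u),\eta_j(u))$ of $u$, and put $c_j=\frac12\eta_j\cdot\eta_j$. Since $\alpha$ vanishes on $Y$,
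$$dc_j=\eta_j\cdot(dx_j-du)=-\eta_j\cdot du.$$
Distinct points of $Y_u$ have distinct $\eta_j$. So no two of the functions $c_j$ coincide identically, and the constructible set where (c) fails has empty interior.

Now let $D$ be the set of real points of $C(W')$ where $\mu_{S'}\ge m$. It is Zariski dense in $C(W')$. By Lemma \ref{exceptional} the semialgebraic set $\pi(D)\subset\R^n$ is Zariski dense, so it has nonempty interior. Fix a sequence $\eps_\nu$ decreasing to zero, to which Proposition \ref{perturb} applies. Avoiding countably many sets of measure zero, we can choose $z_0=(x_0,\eta_0)\in D$ such that $u=\pi(z_0)$ satisfies (a), (b), (c) and also:
\begin{itemize}
\item[(d)] For every $\nu$, the space $\pi^{-1}(u)$ misses the negligible set of Proposition \ref{perturb}, and $\rho_u$ has finitely many critical points on $S_{\eps_\nu}$.
\end{itemize}

\smallskip
\emph{Counting.} Let $c=\rho_u(x_0)=\frac12\eta_0\cdot\eta_0$. By (c) we can choose $\theta>0$ so that $z_0$ is the only point of $Y_u$ with $|\frac12\eta\cdot\eta-c|\le\theta$. We can also require that $c\pm\theta$ are not critical values of $\rho_u$ on any $S_{\eps_\nu}$. For a closed set $T$ write
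$$\beta(T)=b\big(T\cap\{\rho_u\le c+\theta\},\,T\cap\{\rho_u\le c-\theta\}\big).$$
Every critical point of $\rho_u$ on $S'$ gives a point of $Y_u$. So $x_0$ is the only one with value in $[c-\theta,c+\theta]$, and Proposition \ref{morse} iii) gives
$$\beta(S')=\mu_{S'}(z_0)\ge m.$$
Since $g$ is positive and $\Phi$ is monotone, the sets $S_{\eps_\nu}$ decrease and their intersection is $S'$. The pairs defining $\beta$ are compact and triangulable. By the continuity of \v Cech cohomology, the cohomology of the pair for $S'$ is the direct limit of those for $S_{\eps_\nu}$. Hence, for large $\nu$,
\begin{equation}\label{count}
m\le\beta(S_{\eps_\nu})\le\sum_{|\rho_u(x)-c|<\theta}\mu_{S_{\eps_\nu}}(x,x-u).
\end{equation}

By (d), each nonzero term of this sum corresponds to a point $(x,x-u,\eps_\nu)$ of some $\CC_{W,I}$, and the term is at most $2^{|I|}m_W(S)$. These points stay in a bounded set as $\nu\to\infty$. Every accumulation point of them has the form $(z,0)$, with $z\in Y_u$ and $|\frac12\eta\cdot\eta-c|\le\theta$. So they all converge to $(z_0,0)$.

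By (b), the map $(\pi,\eps)$ is finite on an analytic neighborhood of $(z_0,0)$ in $\CC_{W,I}$. The length of the fibers of a finite map is upper semicontinuous. So for large $\nu$ this neighborhood contains at most $a_{W,I}$ points over $(u,\eps_\nu)$. Substituting in (\ref{count}) we obtain (\ref{claim}).
\end{proof}

The case of a single inequality is (\ref{introcut}). It already allows us to intersect two arbitrary sets.

\begin{coro}\label{two}
Let $S,T\subset\R^n$ be closed and semialgebraic, with $\dim(S\cap T)=p\ge0$. Then
$$b(S\cap T)\le2(p+1)\,\Delta_S(1)\,\Delta_T(1).$$
If $S\cap T$ is compact, the factor $p+1$ can be omitted.
\end{coro}

\begin{proof}
The set $S\cap T$ is homeomorphic to $Z=(S\times T)\cap\{\|x-y\|^2\le0\}$. By Theorem \ref{main} and Proposition \ref{basic} iii),
$$\Delta_Z\preceq\Delta_S\Delta_T\cdot(1+2t+2t^2+\cdots).$$
So every coefficient of $\Delta_Z$ is at most $2\Delta_S(1)\Delta_T(1)$. By Proposition \ref{basic} i) at most $p+1$ of them are nonzero, and part ii) concludes the proof.
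\end{proof}

\section{A numerical bound}

We return to the sets $V_j$ of the introduction.

\begin{teo}\label{numerical}
Let $\Q_1,\dots,\Q_\ell\subset\R[x_1,\dots,x_n]$ be finite families of polynomials of degrees at most $d_1,\dots,d_\ell$ respectively, where $1\le d_1\le\dots\le d_\ell$. Let $V_j\subset\R^n$ be the zero set of $\Q_1\cup\dots\cup\Q_j$, and let $n=p_0\ge p_1\ge\dots\ge p_\ell\ge0$ be integers with $\dim V_j\le p_j$. Then
$$b(V_\ell)\le\sum_{i=0}^n\delta_i(V_\ell)\,d_\ell^{\,n-i}\le8^nB,\qquad B=d_\ell^{\,p_{\ell-1}}\prod_{j<\ell}d_j^{\,p_{j-1}-p_j}.$$
\end{teo}

\begin{proof}
The first inequality follows from Proposition \ref{basic} ii).

If $p_j=p_{j-1}$ for some $j<\ell$, we can merge $\Q_j$ into $\Q_{j+1}$ without changing $V_\ell$ or $B$. So we may assume $p_0>\dots>p_{\ell-1}$, and then $\ell\le n+1$.

The set $V_j$ is cut out of $V_{j-1}$ by the single inequality $\sum_{Q\in\Q_j}Q^2\le0$, of degree at most $2d_j$. Theorem \ref{main} and Proposition \ref{basic} i) give
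$$\delta_i(V_j)\le\sum_{i'\le i}(2d_j)^{i-i'}\delta_{i'}(V_{j-1}),\qquad\qquad\delta_i(V_j)=0\quad\text{for }i<n-p_j.$$
Starting from $\Delta_{\R^n}=1$ we obtain
\begin{equation}\label{paths}
\sum_i\delta_i(V_\ell)\,d_\ell^{\,n-i}\le\sum2^{i_\ell}\,d_\ell^{\,n-i_\ell}\prod_{j=1}^\ell d_j^{\,i_j-i_{j-1}},
\end{equation}
where the sum on the right is over the sequences $0=i_0\le i_1\le\dots\le i_\ell\le n$ with $i_j\ge n-p_j$ for all $j$. Since $d_j\le d_{j+1}$, each such sequence satisfies
$$d_\ell^{\,n-i_\ell}\prod_{j=1}^\ell d_j^{\,i_j-i_{j-1}}=d_\ell^{\,n}\prod_{j<\ell}\Big(\frac{d_j}{d_{j+1}}\Big)^{i_j}\le d_\ell^{\,n}\prod_{j<\ell}\Big(\frac{d_j}{d_{j+1}}\Big)^{n-p_j}=B.$$
There are at most $\binom{n+\ell}{n}\le\binom{2n+1}{n}\le4^n$ sequences, and $2^{i_\ell}\le2^n$.
\end{proof}

Next we add inequalities. For polynomials $P_1,\dots,P_s$ and $\sigma\in\{-1,0,1\}^s$, let $R(\sigma)$ be the subset of $V_\ell$ where each $P_i$ has sign $\sigma_i$. Put
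$$D(s,p)=\sum_{j=0}^p2^j\binom sj\binom pj\le(2s+1)^p.$$

\begin{teo}\label{semi}
In the situation of Theorem \ref{numerical}, let $P_1,\dots,P_s$ have degree at most $d$, with $d\ge d_\ell$, and set
$$B'=d^{\,p_\ell}\prod_{j\le\ell}d_j^{\,p_{j-1}-p_j}.$$
Then for every monotone formula $\Phi$
$$b\big(V_\ell\cap\{\Phi(P)\}\big)\le8^nD(s,p_\ell)\,B',\qquad\text{and}\qquad\sum_\sigma b(R(\sigma))\le8^nD(4s,p_\ell)\,B'.$$
\end{teo}

\begin{proof}
Write $p=p_\ell$. The coefficients of $h_d^j$ in degrees at most $q$ add up to at most $\binom qjd^q$. So those of $(1+2h_d)^s$ add up to at most $D(s,q)d^q$. Only the indices with $n-i\le p$ contribute to $\Delta_{V_\ell}$. Therefore Theorems \ref{main} and \ref{numerical} give
$$b\big(V_\ell\cap\{\Phi(P)\}\big)\le D(s,p)\sum_i\delta_i(V_\ell)\,d^{\,n-i}\le D(s,p)\Big(\frac d{d_\ell}\Big)^{p}8^nB,$$
which is the first inequality.

For the second, take a small $\tau>0$ and consider
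$$T=V_\ell\cap\bigcap_{i=1}^s\big(\{P_i\le-\tau\}\cup\{P_i=0\}\cup\{P_i\ge\tau\}\big).$$
This set is defined by a monotone formula in $4s$ inequalities, and it is the disjoint union of the closed sets $T\cap R(\sigma)$. For $\sigma=0$ we have $T\cap R(\sigma)=R(\sigma)$. For $\sigma\ne0$, Hardt's theorem applied to the function $\min_{\sigma_i\ne0}|P_i|$ shows that $T\cap R(\sigma)$ is a deformation retract of $R(\sigma)$. Hence $\sum_\sigma b(R(\sigma))=b(T)$.
\end{proof}

Let us discuss sharpness. Take for $\Q_j$ the polynomials $\prod_{a=1}^{d_j}(x_i-a)$ with $p_j<i\le p_{j-1}$. Then $V_j$ is a disjoint union of affine spaces of dimension $p_j$. If $p_\ell=0$, the set $V_\ell$ consists of exactly $B$ points. If $s\ge p_\ell>0$, let each $P_i$ be a product of $d$ generic affine functions of $x_1,\dots,x_{p_\ell}$. Then the sets $R(\sigma)$ have at least $\binom s{p_\ell}B'$ isolated points in total. So both theorems are sharp up to a factor $O(1)^n$.

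Such a factor is needed already for $\ell=1$ and $d_1=2$, where $B=2^n$. Let $\Pi\subset\R^{12}$ be an affine plane that meets the nonnegative orthant in a $12$-gon, and let $X=\{x\,|\,(x_1^2,\dots,x_{12}^2)\in\Pi\}$. This is a surface tiled by $2^{12}$ copies of the polygon, four at each vertex. Its Euler characteristic is $2^{12}(1-6+3)=-2^{13}$. For $n=12r$ we get $b(X^r)\ge2^{n/12}B$. We do not claim that the base $8$ is the best possible.

\begin{remark}
For fixed $n$, degrees and dimensions, and a fixed formula, Theorems \ref{numerical} and \ref{semi} are first order statements, by Hardt's theorem. So they hold over every real closed field, which is the setting of \cite{BB2,BR}. Notice also that (\ref{paths}) is valid for degrees in any order.
\end{remark}

\section{Examples}

\begin{example}[Intersections of quadrics]\label{ex:quadrics}
Let $X\subset\R^n$ be the set of solutions of $k\ge1$ quadratic equations or weak inequalities, and let $p=\dim X$. We write an equation as two inequalities, and an independent set contains at most one of them. Theorem \ref{main} for conjunctions gives
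$$\Delta_X\preceq(1+2h_2)^k=\Big(\frac{1+3t}{1-t}\Big)^k,$$
and hence
$$\delta_i(X)\le N:=4^k\binom{n+k-1}{k-1}\quad\text{for all }i.$$
If $X$ is compact we get $b(X)\le N$, an affine counterpart of Lerario's bound. For any $X$, the $p$-dimensional part of its Zariski closure has degree at most $N$. Finally, let $Y$ be defined by any number of equations of degree at most $d$, with $d\ge1$. Applying (\ref{introcut}) to their sum of squares we find
$$b(X\cap Y)\le\sum_{q=0}^p\delta_{n-q}(X)\sum_{r=0}^q(2d)^r\le4N(2d)^p.$$
\end{example}

\begin{example}[$k=4$]\label{ex:curve}
The exponent $p$ in the last bound can be far smaller than $n-k$. In $\R^{n+1}$, with $n\ge2$ and coordinates $x_1,\dots,x_n,z$, put $x_0=1$ and consider the four quadrics
$$x_2=x_1^2,\qquad\sum_{j=1}^nx_{j-1}^2=z,\qquad\sum_{j=1}^nx_{j-1}x_j=x_1z,\qquad\sum_{j=1}^nx_j^2=x_2z.$$
They imply $\sum_j(x_j-x_1x_{j-1})^2=0$. So their real intersection $X$ is the curve $x_j=x_1^j$, $z=\sum_jx_1^{2j-2}$, which has degree $2n-2$. Their complex intersection has dimension at least $n-3$. The bound of Example \ref{ex:quadrics} is linear in $d$, as it should be.
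\end{example}

\begin{example}[Quadratic maps]
The exponent $k-1$ persists when the origin of $\R^k$ is replaced by an arbitrary closed semialgebraic set $T\subset\R^k$. Let $q:\R^n\to\R^k$ have quadratic components. The set $q^{-1}(T)$ is homeomorphic to the subset $Z$ of $\R^n\times T$ defined by the $k$ equations $y=q(x)$. By Proposition \ref{basic} iii) and Theorem \ref{main} we have $\Delta_Z\preceq\Delta_T\,(1+2h_2)^k$. Therefore, whenever $q^{-1}(T)$ is compact,
$$b\big(q^{-1}(T)\big)\le4^k\binom{n+2k-1}{k-1}\Delta_T(1).$$
No transversality between $q$ and $T$ is required.
\end{example}

\end{document}
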